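\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathscr F}
\newcommand{\fT}{\mathfrak T}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

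\begin{document}

\title{Rational Dilation for Constrained Algebras and Planar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dritschel, Jury and McCullough found a contractive representation of the Neil algebra which is not $2$-contractive. We show that for every $n$ this algebra has a finite dimensional representation which is $n$-contractive but not $(n+1)$-contractive. The same is true of every connected algebra obtained by imposing finitely many interior constraints on the analytic functions on a bordered Riemann surface, with exactly three exceptions: the algebras of the disk, of an annulus, and of two crossing disks. This determines the distinguished varieties on which rational dilation holds. We also obtain such representations of $R(K)$ for every compact planar set $K$ whose interior has a component of connectivity at least three, finite or infinite.
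\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact bordered Riemann surface with interior $X^\circ$. It may be disconnected, but each component must have nonempty boundary. Write $A(X)$ for the functions continuous on $X$ and analytic in $X^\circ$, with the supremum norm. For a finite set $D$ of interior points with multiplicities, let $I_D$ be the ideal of functions vanishing on $D$. A \emph{constrained algebra} is a unital algebra $\cA$ such that
\[
 I_D\subseteq \cA\subseteq A(X)
\]
for some $D$. It is \emph{connected} if its only idempotents are $0$ and $1$. Examples are the Neil algebra $\CC+z^2A(\overline\DD)$ over the unit disk $\DD$, and $A(X)$ itself when $X$ is connected.

All representations $\pi:\cA\to B(H)$ in this article are unital. Applying $\pi$ entrywise gives a map $\pi^{(n)}$ on $M_n(\cA)$, which is normed by $\|F\|=\sup_x\|F(x)\|$. The representation is \emph{$n$-contractive} if $\|\pi^{(n)}\|\le1$, and \emph{completely contractive} if this holds for all $n$.

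Call a connected constrained algebra \emph{exceptional} if, up to conformal equivalence of $X$, it is the disk algebra, the algebra of an annulus, or the algebra
\[
 \{(f_1,f_2)\in A(\overline\DD)\oplus A(\overline\DD): f_1(0)=f_2(0)\}
\]
of the variety $z^2=w^2$ in $\DD^2$. Contractive representations of these algebras are completely contractive, by theorems of Sz.-Nagy, of Agler \cite{Ag85}, and of Dritschel, Jury and McCullough \cite{DJM}, respectively. Our first theorem says that the list is complete, and that off the list no matrix level controls the next.

\begin{theorem}\label{thm:main}
Let $\cA$ be a connected constrained algebra which is not exceptional. For every $n\ge1$ there is a representation $\pi$ of $\cA$ on a finite dimensional Hilbert space which is $n$-contractive but not $(n+1)$-contractive. Moreover, $\|\pi^{(n+1)}(F)\|>1$ for some $F\in M_{n+1}(\cA)$ which is unitary on $\partial X$ and analytic across it.
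\end{theorem}

Corollary \ref{cor:codim} extends the classification to all closed unital subalgebras of finite codimension in $A(X)$, and Corollary \ref{cor:variety} applies it to distinguished varieties.

For subsets of the plane, neither finite connectivity nor any regularity of the boundary is needed. Let $R(K)$ be the uniform closure on $K$ of the rational functions with poles off $K$.

\begin{theorem}\label{thm:planar}
Let $K\subseteq\CC$ be compact. Suppose the interior of $K$ has a component $\Omega$ whose complement in the Riemann sphere has at least three components. For every $n\ge1$ there is a matrix $T$ with spectrum in $\Omega$ such that the representation $f\mapsto f(T)$ of $R(K)$ is $n$-contractive but not $(n+1)$-contractive.
\end{theorem}

\subsection{Rational dilation}

Rational dilation holds on a compact set $K$ if every operator (or commuting tuple) having $K$ as a spectral set dilates to a normal one with spectrum in the Shilov boundary. By Arveson's theorem \cite{Arv}, this means that every contractive representation of $R(K)$ is completely contractive.

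The first planar counterexamples, on triply connected domains, are due to Agler, Harland and Raphael \cite{AHR} and to Dritschel and McCullough \cite{DM}. Pickering \cite{P} treated finitely connected domains with two or more holes and hyperelliptic Schottky double. It is suggested in \cite{DJM} that the last hypothesis is superfluous, and the case $n=1$ of either theorem above confirms this.

The main theorem of \cite{DJM} is Theorem \ref{thm:main} for the Neil algebra and $n=1$. Dritschel and Undrakh \cite{DU} extended it, again for $n=1$, to $\CC+BA(\overline\DD)$ for a finite Blaschke product $B$ of degree at least two, and to certain subalgebras of these. I know of no earlier result for $n\ge2$ for any of these domains or algebras. In several variables, Mandal and Ray \cite{MR} recently disproved rational dilation on the tetrablock by operator space methods.

Several ingredients below are borrowed. The cone separation argument is that of \cite{DM,DJM}, with matrix valued test functions, and the passage from the cone to a unitary matrix is Agler's \cite{Ag90}. Functions of positive real part are described by linearly constrained measures, as in \cite{AHR,DM,DP,BG}. The measure in Section \ref{sec:counter} is modeled on those used for symmetric domains in \cite{DM,P}.

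The new step is the proof that a given function lies outside the cone. Membership exhibits its Cayley transform as a limit of compressions of functions built from $n\times n$ blocks. We arrange that the Cayley transform has only trivial dilations, an analogue of the maximality used in \cite{DM2} to produce boundary representations. Its values then inherit the polynomial identities of $n\times n$ matrices.

Section \ref{sec:algebras} contains the function theory of constrained algebras and Section \ref{sec:cone} the cone. The counterexample is constructed in Section \ref{sec:counter}, and Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}. Section \ref{sec:planar}, which depends only on Section \ref{sec:cone}, proves Theorem \ref{thm:planar} by perturbing the Ahlfors function.

\section{Functions of positive real part}\label{sec:algebras}

Fix a connected constrained algebra $\cA\supseteq I_D$. The \emph{jet} of an analytic function on $X^\circ$ is its class modulo the functions vanishing on $D$. Every jet is attained in $A(X)$. Let $\cO$ be the algebra of analytic functions on $X^\circ$ having the jet of a member of $\cA$. It is closed under locally uniform limits. Since a finite dimensional unital algebra is inverse closed, $M_m(\cO)$ contains the inverse of each of its pointwise invertible members.

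\begin{lemma}\label{lem:max}
If $X$ is the disjoint union of nonempty closed sets $X'$ and $X''$, then there are interior points $p'\in X'$ and $p''\in X''$ with $f(p')=f(p'')$ for all $f\in\cO$. Consequently, $f\in\cO$ is constant if it is locally constant, if $|f|$ attains its maximum, or if $\re f$ attains its minimum.
\end{lemma}

\begin{proof}
Otherwise $\cA$ separates each point of $D\cap X'$ from each point of $D\cap X''$, and a generic $f\in\cA$ separates all these pairs at once. A suitable polynomial in $f$ has the same jet as the indicator function of $X'$. That function then lies in $\cA$, contrary to connectedness.

In each of the three listed cases, $f$ takes a value $c$ with the property that $f\equiv c$ on every component where $c$ is taken. By the first statement, these components exhaust $X$.
\end{proof}

Fix a smooth length element $ds$ on $\partial X$, and let $P(z,x)$ be the Poisson kernel with respect to it. The formula $P[\mu]=\int P(\cdot,x)\,d\mu(x)$ gives a bijection from positive matrix measures on $\partial X$ to positive semidefinite harmonic functions on $X^\circ$. Let $b$ be the first Betti number of $X$, let $c$ be its number of components, and put
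\[
 d=\dim A(X)/\cA,\qquad g=b+2d-c+1.
\]

\begin{lemma}\label{lem:herglotz}
There is a continuous map $u=(u_1,\dots,u_g):\partial X\to\RR^g$ with linearly independent entries such that:
\begin{enumerate}[(i)]
\item for a selfadjoint $m\times m$ matrix measure $\mu$, the function $P[\mu]$ is the real part of a member of $M_m(\cO)$ if and only if $\int u_j\,d\mu=0$ for all $j$;
\item on the boundary of each component of $X$, a real linear combination of the $u_j$ either vanishes identically or has finitely many zeros.
\end{enumerate}
Furthermore, $g\ge2$ unless $\cA$ is exceptional.
\end{lemma}

\begin{proof}
A real harmonic function is $\re f$ for an analytic $f$ exactly when its $b$ conjugate periods vanish. Then $f$ is unique modulo the space $\mathcal K$ of imaginary locally constant functions. It can be chosen in $\cO$ exactly when its jet vanishes in $A(X)/(\cA+\mathcal K)$, a space of real dimension $2d-(c-1)$.

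This gives $g$ real linear conditions. They are continuous for locally uniform convergence, and we extend them continuously to all harmonic functions. They are independent on harmonic functions continuous on $X$, since periods and jets can be prescribed. Applying them to $P(\cdot,x)$ defines $u(x)$ and proves (i) for $m=1$. For general $m$, expand in a basis of selfadjoint matrices.

If $v$ is a real combination of the $u_j$, then $v\,ds$ annihilates $\cA$, and so $I_D$. By the F.~and M.~Riesz theorem for bordered surfaces \cite{Roy}, a measure annihilating $A(X)$ is the boundary value of an analytic differential of class $H^1$. Hence $v\,ds$ is the boundary value of such a differential with poles allowed on $D$. Being real on $\partial X$, it continues across $\partial X$ by reflection. This gives (ii).

Finally, $d\ge c-1$, because the only locally constant functions in $\cA$ are constant. Since $g=b+(c-1)+2(d-c+1)$, the inequality $g\le1$ forces $(b,c,d)$ to be $(0,1,0)$, $(1,1,0)$ or $(0,2,1)$. The first two cases are the disk and the annulus. In the third, $X$ consists of two disks, and by Lemma \ref{lem:max} the single constraint identifies a point of one with a point of the other.
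\end{proof}

For the Neil algebra, $g=2$ and $u(e^{i\theta})=(\cos\theta,\sin\theta)$. The cube roots of unity then serve as the points in the next lemma.

\begin{lemma}\label{lem:simplex}
Suppose $g\ge1$. There are distinct $x_0,\dots,x_g\in\partial X$ and weights $\alpha_i>0$ such that $\sum\alpha_iu(x_i)=0$ and any $g$ of the vectors $u(x_i)$ are linearly independent.
\end{lemma}

\begin{proof}
Choose $y_1,y_2,\dots\in\partial X$ independently at random with respect to normalized length. Almost surely they are distinct and dense. By Lemma \ref{lem:herglotz}(ii), almost surely they also have the following property: if $u(y_i)$ lies in the span of finitely many $u(y_j)$ with $j\ne i$, then this span contains $u(\partial X')$, where $X'$ is the component containing $y_i$. Fix such a sequence.

Since $\int u\,ds=0$ and the $u_j$ are independent, no closed half-space bounded by a hyperplane through $0$ contains $u(\partial X)$. So $0$ is in the convex hull of the $u(y_i)$. Choose a minimal subset $\{x_0,\dots,x_k\}$ with this property, and write $\sum\alpha_iu(x_i)=0$ with $\alpha_i>0$. Every linear relation among the $u(x_i)$ is a multiple of this one, since any other could be used to eliminate a point. Thus any $k$ of these vectors form a basis of the span $E$ of all of them.

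The function $\sum\alpha_iP(\cdot,x_i)$ is the real part of a member of $\cO$, and so it is strictly positive by Lemma \ref{lem:max}. Hence every component of $X$ contains some $x_i$. The choice of the sequence now gives $u(\partial X)\subseteq E$, and therefore $k=g$.
\end{proof}

\section{Matrix test functions and their cone}\label{sec:cone}

In this section $(A,\Omega)$ is either $(\cA,X^\circ)$, or $R(K)$ together with a component of the interior of $K$. Fix $a\in\Omega$ and put
\[
 \mathcal B_n=\{\psi\in M_n(A):\|\psi\|<1,\ \psi(a)=0\}.
\]
Let $\cS_n$ be the closure of $\mathcal B_n$ under locally uniform convergence on $\Omega$. By Montel's theorem $\cS_n$ is compact, and its topology is also that of pointwise convergence. The maximum principle (Lemma \ref{lem:max} in the first case) shows that $\|\psi(x)\|<1$ for $\psi\in\cS_n$ and $x\in\Omega$.

Let $\cR_{m,n}$ be the set of $m\times m$ functions $\Theta$ given by
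\begin{equation}\label{eq:real}
 (I-\Theta)^{-1}=V^*(I-\Psi)^{-1}V,\qquad \Psi=ZU,
\end{equation}
where $Z$ is a finite direct sum of members of $\mathcal B_n$, $U$ is a constant unitary matrix, and $V$ is a constant isometry with domain $\CC^m$. The right side has real part greater than $\frac12I$, so any such data define a function $\Theta\in\mathcal B_m$. Note that $\Psi(x)\Psi(y)^*=Z(x)Z(y)^*$ is block diagonal with $n\times n$ blocks.

\subsection{The matrix cone}

For a finite set $\fs\subseteq\Omega$ containing $a$, let $C_\fs$ be the cone of finite sums of kernels
\[
 \bigl(H(x)(I-\psi(x)\psi(y)^*)H(y)^*\bigr)_{x,y\in\fs},
 \qquad \psi\in\cS_n,\quad H:\fs\to M_{m\times n}(\CC).
\]
For $\Phi\in\cS_m$, write $\Sigma_{\Phi,\fs}=(I-\Phi(x)\Phi(y)^*)_{x,y\in\fs}$.

\begin{lemma}\label{lem:cone}
The cone $C_\fs$ is closed. If $\Sigma_{\Phi,\fs}\in C_\fs$ for every $\fs$, then $\Phi$ is in the closure of $\cR_{m,n}$.
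\end{lemma}

\begin{proof}
The generating kernels with $\sum_x\tr H(x)H(x)^*=1$ form a compact set on which the trace is strictly positive. Their convex hull is compact and omits $0$, so the cone is closed.

Suppose $\Sigma_{\Phi,\fs}\in C_\fs$. Collecting terms gives a finite direct sum $Z$ of members of $\cS_n$ and a function $H$ such that, on $\fs\times\fs$,
\[
 I+H(x)Z(x)Z(y)^*H(y)^*=\Phi(x)\Phi(y)^*+H(x)H(y)^*.
\]
Hence there is a unitary matrix with
\[
 \begin{pmatrix}I&H(x)Z(x)\end{pmatrix}
 \begin{pmatrix}U_{11}&U_{12}\\U_{21}&U_{22}\end{pmatrix}
 =\begin{pmatrix}\Phi(x)&H(x)\end{pmatrix},\qquad x\in\fs.
\]
Taking $x=a$ gives $U_{11}=0$. It follows that $V=U_{12}^*$ is an isometry, $U_{22}V=0$, and $U=U_{22}+U_{21}U_{12}$ is unitary. From $HZU_{21}=\Phi$ and $V^*+HZU_{22}=H$ we obtain
\[
 HV=I,\qquad H(I-ZU)=(I-\Phi)V^*.
\]
Thus $(I-\Phi)^{-1}=V^*(I-ZU)^{-1}V$ on $\fs$. Approximating the summands of $Z$ by members of $\mathcal B_n$, we can approximate $\Phi$ on $\fs$ by members of $\cR_{m,n}$.
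\end{proof}

\subsection{Separation from the cone}

\begin{proposition}\label{prop:sep}
Suppose $\Phi\in\cS_m$ is not in the closure of $\cR_{m,n}$. Then $A$ has a finite dimensional $n$-contractive representation $\pi$, depending only on the values of functions on a finite subset of $\Omega$, such that $\|\pi^{(m)}(\Phi^t)\|>1$. In particular, $\pi$ is not $m$-contractive.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cone}, there are a finite set $\fs$ and a real linear functional $\Lambda$ on selfadjoint kernels with $\Lambda\ge0$ on $C_\fs$ and $\Lambda(\Sigma_{\Phi,\fs})<0$. Extend $\Lambda$ complex linearly. Since $0\in\cS_n$, the form $\langle f,h\rangle=\Lambda(fh^*)$ on functions from $\fs$ to $\CC^m$ is positive semidefinite. If $H$ has columns $f_i$ and $\psi$ is a square matrix function of matching size, then
\begin{equation}\label{eq:gns}
 \Lambda\bigl(H(I-\psi\psi^*)H^*\bigr)
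 =\sum_i\|f_i\|^2-\sum_j\Bigl\|\sum_i\psi_{ij}f_i\Bigr\|^2 .
\end{equation}
This is nonnegative for $\psi\in\mathcal B_n$. So multiplication by $A$ preserves null vectors and defines a representation $\pi$ on the quotient, with $\|\pi^{(n)}(\psi^t)\|\le1$ for $\psi\in\mathcal B_n$.

The set $\mathcal B_n$ is invariant under transposition. Any $F\in M_n(A)$ with $\|F\|<1$ equals $\mathfrak m(\psi)$ for some $\psi\in\mathcal B_n$, where $F_0=F(a)$ and
\[
 \mathfrak m(Y)=F_0+(I-F_0F_0^*)^{1/2}Y(I+F_0^*Y)^{-1}(I-F_0^*F_0)^{1/2}.
\]
This M\"obius map takes contractions to contractions, so $\pi$ is $n$-contractive. Finally, \eqref{eq:gns} with $H=I_m$ and $\psi=\Phi$ gives $\|\pi^{(m)}(\Phi^t)\|>1$. The same inequality holds for nearby members of $\mathcal B_m$.
\end{proof}

The block size will be detected by the following lemma.

\begin{lemma}\label{lem:pi}
Let $V_k:\CC^m\to(\CC^n)^{N_k}$ be isometries. Let $\fT$ be the set of $B\in M_m(\CC)$ for which there is a bounded sequence of block diagonal matrices $T_k$, with $n\times n$ blocks, such that $\|T_kV_k-V_kB\|\to0$. Then $\fT$ is a unital subalgebra of $M_m(\CC)$, and it is proper if $m>n$.
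\end{lemma}

\begin{proof}
The defining relation respects sums and products. So $\fT$ is an algebra satisfying every polynomial identity of $M_n(\CC)$. The standard identity of degree $2n$ holds in $M_n(\CC)$ and fails in $M_m(\CC)$ for $m>n$ \cite{AL}.
\end{proof}

From now on $m=n+1$. Let $P_1,\dots,P_m$ and $Q_1,\dots,Q_m$ be the rank one projections onto the standard basis and the discrete Fourier basis of $\CC^m$. Together they generate $M_m(\CC)$, since the $P_iQ_1P_j$ are nonzero multiples of the matrix units.

\section{Construction of the counterexample}\label{sec:counter}

Let $\cA$ be connected and not exceptional, so that $g\ge2$. Take $x_i$ and $\alpha_i$ from Lemma \ref{lem:simplex} and put $\nu=\sum\alpha_i\delta_{x_i}$. We will split the atoms of $\nu I$ at $x_1$ and $x_2$ along the two families of projections, leaving the atom at $x_0$ in place.

For $s\in\partial X$ near $x_1$, there is a unique real measure $\nu_s$ supported on $\{x_0,s,x_2,\dots,x_g\}$ with $\int u\,d\nu_s=0$ and $\nu_s(\{x_2\})=\alpha_2$. For $t$ near $x_2$, there is likewise a unique $\nu'_t$ supported on $\{x_0,x_1,t,x_3,\dots,x_g\}$ with $\int u\,d\nu'_t=0$ and $\nu'_t(\{x_1\})=\alpha_1$. The weights of these measures tend to the $\alpha_i$ as $s\to x_1$ and $t\to x_2$. Choose distinct points $s_1,\dots,s_m$ near $x_1$ and $t_1,\dots,t_m$ near $x_2$, all different from the $x_i$, and set
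\begin{equation}\label{eq:mu}
 \mu=\sum_{j=1}^m\nu_{s_j}P_j+\sum_{j=1}^m\nu'_{t_j}Q_j-\nu I.
\end{equation}
Then $\int u_j\,d\mu=0$ for all $j$. Write $\hat u(x)=(P(a,x),u(x))\in\RR^{g+1}$.

\begin{lemma}\label{lem:mu}
If the $s_j$ and $t_j$ are close enough to $x_1$ and $x_2$, then:
\begin{enumerate}[(i)]
\item $\mu$ has positive definite mass at $x_i$ for $i\ne1,2$, a positive multiple of $P_j$ at $s_j$, a positive multiple of $Q_j$ at $t_j$, and no other mass;
\item $M=P[\mu](a)$ is positive definite;
\item if $\tau$ is a $\CC^m$-valued measure with $\tau(E)\in\ran\mu(E)$ for all Borel sets $E$ and $\int\hat u\otimes d\tau=0$, then $\tau=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The masses in \eqref{eq:mu} cancel at $x_1$ and $x_2$, and at any other $x_i$ the mass tends to $\alpha_iI$. Also $M$ tends to $P[\nu](a)I$, and $P[\nu](a)>0$ by Lemma \ref{lem:max}. This proves (i) and (ii).

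By (i), a measure as in (iii) has the form
\[
 \tau=\sum_{i\ne1,2}\xi_i\delta_{x_i}+\sum_jP_j\xi_1\delta_{s_j}+\sum_jQ_j\xi_2\delta_{t_j},
 \qquad \xi_0,\dots,\xi_g\in\CC^m.
\]
The linear map $(\xi_i)\mapsto\int\hat u\otimes d\tau$ tends to $(\xi_i)\mapsto\sum\hat u(x_i)\otimes\xi_i$. The vectors $\hat u(x_i)$ are independent, because the relations among the $u(x_i)$ are the multiples of $(\alpha_i)$ and $P[\nu](a)\ne0$. So the limiting map is injective, as are all nearby maps.
\end{proof}

Fix such points. By Lemma \ref{lem:herglotz}, there is $G\in M_m(\cO)$ with
\[
 \re G=M^{-1/2}P[\mu]M^{-1/2},\qquad G(a)=I.
\]
Define
\begin{equation}\label{eq:Phi}
 \Phi=(G-I)(G+I)^{-1}.
\end{equation}
By reflection, $G$ is meromorphic across $\partial X$, and $\re G=0$ there except at the atoms. So the bounded function $\Phi$ is analytic across $\partial X$ and unitary on it. It belongs to $M_m(\cA)$ and vanishes at $a$, whence $\Phi\in\cS_m$.

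The next lemma says that $G$ has only trivial dilations.

\begin{lemma}\label{lem:maximal}
Suppose $\hat G\in M_{m+1}(\cO)$ satisfies $\re\hat G\succeq0$ and $\hat G(a)=I$, and has $G$ as its upper left corner. Then $\hat G$ is block diagonal.
\end{lemma}

\begin{proof}
Multiply $\hat G$ on both sides by $M^{1/2}\oplus1$. The real part of the result is the Poisson integral of a positive measure
\[
 \begin{pmatrix}\mu&\tau\\\tau^*&\mu'\end{pmatrix}.
\]
Positivity gives $\tau(E)\in\ran\mu(E)$. Lemma \ref{lem:herglotz}(i) and the value at $a$ give $\int\hat u\otimes d\tau=0$. Hence $\tau=0$. The off-diagonal part of $\hat G$ thus has zero real part, so it is locally constant. By Lemma \ref{lem:max} it is constant, and it vanishes at $a$.
\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}

By Proposition \ref{prop:sep}, it is enough to show that the function $\Phi$ in \eqref{eq:Phi} is not in the closure of $\cR_{m,n}$. The theorem then holds with $F=\Phi^t$. Suppose instead that $\Theta_k\to\Phi$, where $\Theta_k$ is given by \eqref{eq:real} with data $\Psi_k$ and $V_k$. Let $\fT$ be the algebra attached to $(V_k)$ in Lemma \ref{lem:pi}.

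\begin{lemma}\label{lem:inT}
For all $x,y\in X^\circ$, the matrix $\Phi(x)\Phi(y)^*$ lies in $\fT$.
\end{lemma}

\begin{proof}
Let $G_k=(I+\Psi_k)(I-\Psi_k)^{-1}$. By \eqref{eq:real}, $V_k^*G_kV_k\to G$. We claim that for each $x$,
\begin{equation}\label{eq:reduce}
 \|G_k(x)V_k-V_kG(x)\|\to0,\qquad \|G_k(x)^*V_k-V_kG(x)^*\|\to0.
\end{equation}
If not, then along a subsequence there are unit vectors $\xi_k\perp\ran V_k$ such that $\xi_k^*G_k(x)V_k$ or $V_k^*G_k(x)\xi_k$ is bounded away from zero. Compress $G_k$ by the isometry $(V_k\ \ \xi_k)$. The compressions are Cayley transforms of members of $\mathcal B_{m+1}$. Since $\cS_{m+1}$ is compact, a subsequence converges to a function $\hat G$ as in Lemma \ref{lem:maximal}. But $\hat G(x)$ is not block diagonal. This contradiction proves \eqref{eq:reduce}.

Now $\Psi_k=I-2(G_k+I)^{-1}$ and $\|(G_k+I)^{-1}\|\le1$. So \eqref{eq:reduce} also holds with $\Psi_k,\Phi$ in place of $G_k,G$. Therefore
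\[
 \|\Psi_k(x)\Psi_k(y)^*V_k-V_k\Phi(x)\Phi(y)^*\|\to0,
\]
and $\Psi_k(x)\Psi_k(y)^*$ is a block diagonal contraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $y\to x_0$ along the normal. Since $\mu(\{x_0\})$ is positive definite, the least eigenvalue of $\re G(y)$ tends to infinity, and so $\Phi(y)\to I$. The algebra $\fT$ is finite dimensional, hence closed. By Lemma \ref{lem:inT} it contains $\Phi(x)$ and $\Phi(x)^*$, and therefore $\re G(x)$, for every $x$.

By uniqueness of the Poisson representation, a linear functional vanishing on $\fT$ vanishes on each atom of the measure of $\re G$. Thus $\fT$ contains all the matrices
\[
 M^{-1/2}P_jM^{-1/2},\qquad M^{-1/2}Q_jM^{-1/2}.
\]
Summing the first family gives $M^{-1}\in\fT$, and so $M^{1/2}\in\fT$. Hence $\fT$ contains every $P_j$ and $Q_j$, and $\fT=M_m(\CC)$. This contradicts Lemma \ref{lem:pi}.
\end{proof}

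\subsection{Boundary constraints and distinguished varieties}

For a finite set $E\subseteq\partial X$, put $I_{D,E}=\{f\in I_D:f|_E=0\}$. We use two consequences of the description of the closed ideals of $A(X)$ \cite{Vo}. Every closed ideal of finite codimension is some $I_{D,E}$. So is the closed ideal generated by a function analytic across $\partial X$ with finitely many zeros.

Let $\cB$ be any closed unital subalgebra of finite codimension in $A(X)$. The kernel of its action on $A(X)/\cB$ is a closed ideal of $A(X)$ of finite codimension. Hence $\cB$ contains some $I_{D,E}$. The constrained algebra $\cA=\cB+I_D$ is a finite direct sum of connected constrained algebras, which we call the \emph{pieces} of $\cB$.

\begin{corollary}\label{cor:codim}
If every piece of $\cB$ is exceptional, then contractive representations of $\cB$ are completely contractive. Otherwise, for every $n$, $\cB$ has a finite dimensional representation which is $n$-contractive but not $(n+1)$-contractive.
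\end{corollary}

\begin{proof}
A contractive representation takes idempotents of norm one to orthogonal projections, and so it splits along direct sums. The statement for $\cA$ therefore follows from Theorem \ref{thm:main} and the three positive results quoted before it.

To pass to $\cB$, work in $C(X)^{**}$. Let $e_x$ be the minimal projection at $x\in E$ and let $e=\sum e_x$. Each $x\in E$ is a peak point for $A(X)$, so $e_x\in I_D^{**}$, and $I_D^{**}$ is spanned by $I_{D,E}^{**}$ and the $e_x$. Hence
\[
 (1-e)\cB^{**}=(1-e)\cA^{**}=:\mathscr N,\qquad \cA^{**}=\mathscr N\oplus\CC^E.
\]
The kernel of multiplication by $1-e$ on $\cB^{**}$ is a subalgebra of $\CC^E$, so it is a copy of some $\CC^k$, with unit $e'$. Multiplication by $1-e$ maps $(1-e')\cB^{**}$ isomorphically onto $\mathscr N$. This map is completely isometric, because evaluations at points of $E$ become multiplicative functionals on $\mathscr N$, and such functionals are completely contractive. Thus $\cB^{**}\cong\mathscr N\oplus\CC^k$.

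A contractive representation extends weak-$*$ continuously to the bidual, with the same norm at each matrix level. So, apart from completely contractive summands, the contractive representations of both $\cA$ and $\cB$ correspond to the weak-$*$ continuous contractive representations of $\mathscr N$.
\end{proof}

A \emph{distinguished variety} is a nonempty set $\cV=C\cap\DD^2$, where $C$ is an algebraic curve and $\overline\cV$ meets the boundary of the bidisk only in the torus $\mathbb T^2$.

\begin{corollary}\label{cor:variety}
Rational dilation holds on $\overline\cV$ if and only if each connected component of $\cV$ is biholomorphic to the disk, to an annulus, or to $\{(z,w)\in\DD^2:z^2=w^2\}$. In every other case, $R(\overline\cV)$ has for each $n$ a finite dimensional representation which is $n$-contractive but not $(n+1)$-contractive.
\end{corollary}

\begin{proof}
Discard the irreducible components of $C$ which miss $\DD^2$. Then $C$ is symmetric under reflection in the torus and lies in $\DD^2\cup\mathbb T^2\cup(\CC\setminus\overline\DD)^2$ \cite{AM,Kn}. Hence the preimage $X$ of $\overline\cV$ in the normalization of $C$ is a compact bordered surface, whose boundary is fixed by the reflection. Pull $R(\overline\cV)$ back to a closed subalgebra $\cB$ of $A(X)$.

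If $p$ is a reduced equation for $C$, then $h=\partial p/\partial w$ is a universal denominator: for $f$ analytic near $X$, the function $hf$ is analytic on $C$ near $\overline\cV$. By the Oka--Weil theorem, $hf\in\cB$. Such $f$ are dense in $A(X)$, so $\cB$ contains the closed ideal $I_{D,E}$ generated by $h$. The algebra $\cB+I_D$ consists of the members of $A(X)$ which are analytic on $\cV$. Thus the pieces of $\cB$ are the algebras of the components of $\cV$, and Corollary \ref{cor:codim} applies.
\end{proof}

\section{Rational dilation for compact planar sets}\label{sec:planar}

Let $K$ and $\Omega$ be as in Theorem \ref{thm:planar}. There may be no boundary arcs along which to move atoms. Instead we work on smooth approximating domains and construct functions which are inner up to a third order error, with uniform bounds.

Choose bounded finitely connected domains $\Omega_k\supseteq\overline\Omega$ which lie within distance $1/k$ of $K$ and have analytic boundary disjoint from $K$. Let $A_k=A(\overline{\Omega_k})$. By Runge's theorem, a member of $A_k$, extended by zero to $K\setminus\Omega_k$, belongs to $R(K)$. The index $k$ is suppressed on other objects attached to $\Omega_k$, and \emph{uniformly} means independently of $k$.

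Let $\Gamma=\partial\Omega_k$, with unit tangent $\mathbf t$ and arc length $ds$. Let $S$ and $L$ be the Szeg\H{o} and Garabedian kernels of $\Omega_k$. We use the following classical facts \cite{Bell}.
\begin{enumerate}[(a)]
\item The function $L(z,w)-\frac1{2\pi(z-w)}$ is analytic, antisymmetric and smooth up to the boundary. The kernel $S$ is Hermitian and smooth off the boundary diagonal.
\item $\overline{S(z,w)}=-iL(z,w)\mathbf t(z)$ for $z\in\Gamma$ and $w\ne z$.
\item For $w\in\Omega_k$, the function $L(\cdot,w)$ has no zeros on $\overline{\Omega_k}$. The Ahlfors function $S(\cdot,w)/L(\cdot,w)$ maximizes the derivative at $w$ among maps into $\DD$, and this derivative is $2\pi S(w,w)$.
\end{enumerate}
By (b) and (c), $\int_\Gamma|L(z,w)|^2ds=S(w,w)$ is uniformly bounded above and away from zero for $w$ in a compact subset of $\Omega$. By (a) and (b),
\begin{equation}\label{eq:positive}
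 L(z,w)^2\,\mathbf t(z)\mathbf t(w)=|L(z,w)|^2,\qquad z,w\in\Gamma,\ z\ne w.
\end{equation}

\subsection{A Harnack inequality for the Garabedian kernel}

\begin{lemma}\label{lem:harnack}
Let $q_w(z)=\partial_wL(z,w)/L(z,w)$. For $z\in\Gamma$ and $w,w'$ in a compact subset of $\Omega$, both $q_w(z)$ and $L(z,w')/L(z,w)$ are uniformly bounded.
\end{lemma}

\begin{proof}
Fix distinct $z,z'\in\Gamma$ and square roots $\lambda,\lambda'$ of $\mathbf t(z),\mathbf t(z')$. For $c>0$, put $f=\lambda L(z,\cdot)-c\lambda'L(z',\cdot)$. By \eqref{eq:positive}, $f\sqrt{\mathbf t}$ is real on $\Gamma$. So $f^2dw$ extends meromorphically to the double of $\Omega_k$, with two double poles. If $\Gamma$ consists of $h+1$ curves, the double has genus $h$, and this differential has $2h+2$ zeros.

A continuous branch of $\sqrt{\mathbf t}$ changes sign around each curve. Hence $f$ vanishes somewhere on each curve containing neither $z$ nor $z'$, which accounts for at least $2(h-1)$ zeros of $f^2dw$. A zero of $f$ in $\Omega_k$, together with its mirror image, accounts for four. So $f$ has at most one zero in $\Omega_k$.

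Thus the zero-free function $\rho=\lambda L(z,\cdot)/(\lambda'L(z',\cdot))$ takes each positive value at most once. On a disk in $\Omega$ with center $w$ and radius $r$, the image of $\log\rho$ therefore contains no disk of radius $3\pi$. Bloch's theorem gives
\[
 |q_w(z)-q_w(z')|=|\rho'(w)/\rho(w)|\le\kappa/r
\]
for an absolute constant $\kappa$. By (a) and (c), $q_w(z)-(z-w)^{-1}$ is in $A_k$ as a function of $z$, and it vanishes at $z=w$. The maximum principle, applied to this function minus $q_w(z')$, gives $|q_w(z')|\le(\kappa+1)/r$. The second bound follows by integrating along paths in $\Omega$.
\end{proof}

\subsection{Two real differentials}

Partition the complement of $\Omega$ in the sphere into nonempty compact sets $E_0,E_1,E_2$. Each $\Omega\cup E_j$ is open and connected. Each $E_j$ meets $\partial\Omega\subseteq\partial K$, so $E_j\setminus K$ is a nonempty open set. Choose smooth real functions $\chi_j$ with sum $1$ such that $\chi_j=\delta_{ij}$ near $E_i$. Put
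\[
 \ell_j(f)=\int_\Omega f\,d\chi_j\wedge dz,\qquad \Gamma_j=\Gamma\cap E_j.
\]
The functional $\ell_j$ has compact support in $\Omega$, does not depend on $k$, and vanishes on derivatives of functions analytic in $\Omega$. By Stokes' theorem, $\ell_j(f)=\int_{\Gamma_j}f\,dz$ for $f\in A_k$.

By (a), $L(z,w)^2-(2\pi)^{-2}(z-w)^{-2}$ has no singularity on the diagonal. Applying $\ell_j$ to it in the variable $w$ defines a function $\omega_j\in A_k$, and $\omega_0+\omega_1+\omega_2=0$. On $\Gamma$ we have $\omega_j(z)=\ell_j(L(z,\cdot)^2)$. So Lemma \ref{lem:harnack} gives, for any fixed $a\in\Omega$, a uniform estimate
\begin{equation}\label{eq:omegabound}
 |\omega_j(z)|\le\kappa_a|L(z,a)|^2,\qquad z\in\Gamma.
\end{equation}

Identify $t\in\RR^3$ with the function on $\Gamma$ equal to $t_j$ on $\Gamma_j$, and write $\omega_t=\sum t_j\omega_j$. For $z\in\Gamma\setminus\Gamma_j$, Stokes' theorem gives $\omega_j(z)=\int_{\Gamma_j}L(z,w)^2dw$. With \eqref{eq:positive} and $\sum\omega_j=0$, this yields
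\begin{equation}\label{eq:omega}
 \omega_t(z)\mathbf t(z)=\int_\Gamma(t(w)-t(z))\,|L(z,w)|^2\,ds(w),\qquad z\in\Gamma.
\end{equation}
In particular, $\omega_j\,dz$ is a real measure on $\Gamma$. By \eqref{eq:omegabound} and Cauchy's formula, we may pass to a subsequence along which $\omega_j\to\omega_j^\infty$ locally uniformly on $\Omega$.

\begin{lemma}\label{lem:indep}
There is a point $a\in\Omega$ at which $\omega_1^\infty(a)$ and $\omega_2^\infty(a)$ are linearly independent over $\RR$.
\end{lemma}

\begin{proof}
A real valued meromorphic function is constant. So if the lemma fails, then $\sum t_j\omega_j^\infty\equiv0$ for some nonzero $t$ with $t_0=0$. By \eqref{eq:omega},
\[
 \frac12\iint(t(z)-t(w))^2|L(z,w)|^2\,ds\,ds
 =-\int_\Gamma t\,\omega_t\,dz=-\sum_jt_j\ell_j(\omega_t)\to0.
\]
Since $|L|=|S|$ on $\Gamma\times\Gamma$, the commutator $[t,\Pi]$ of $t$ with the Szeg\H{o} projection tends to zero in Hilbert--Schmidt norm.

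Fix $z_0\in\Omega$ and let $f=2\pi(z-z_0)L(z,z_0)$. Then $f\in A_k$, $f(z_0)=1$, and $f$ is uniformly bounded in $L^2(ds)$. If $r$ is rational with poles off $K$, then $r\in A_k$ for large $k$. Cauchy's theorem gives
\[
 \int_\Gamma rf^2\,dz=0,\qquad
 \int_\Gamma t\,rf^2\,dz=\int_\Gamma\bigl([t,\Pi](rf)\bigr)f\,dz\to0.
\]
Along a further subsequence, the measures $(2\pi i)^{-1}f^2dz|_{\Gamma_j}$ converge weak-$*$ to measures $\tau_j$ on $K\cap E_j$. Their Cauchy transforms $c_j(p)=\int(z-p)^{-1}d\tau_j(z)$ vanish at infinity and satisfy
\[
 \sum c_j(z_0)=1,\qquad \sum c_j=\sum t_jc_j=0\quad\text{off }K.
\]

Let $\{i,j,l\}=\{0,1,2\}$. The function $(t_j-t_i)c_j+(t_l-t_i)c_l$ is analytic on $\Omega\cup E_i$ and zero on $E_i\setminus K$. Hence it is zero on $\Omega\cup E_i$. So $(t_j-t_i)c_j$ off $E_j$ and $-(t_l-t_i)c_l$ off $E_l$ define a single analytic function on the sphere. It vanishes at infinity, and therefore $(t_j-t_i)c_j(z_0)=0$. As $t$ is not constant, for each $j$ there is an $i$ with $t_i\ne t_j$. Thus every $c_j(z_0)$ is zero, a contradiction.
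\end{proof}

\subsection{Perturbations of the Ahlfors function}

Take the point $a$ of Lemma \ref{lem:indep} as the base point in Section \ref{sec:cone}, and put
\[
 \phi=\frac{S(\cdot,a)}{L(\cdot,a)},\qquad \gamma=2\pi S(a,a),\qquad q=q_a,\qquad
 d\sigma=\frac{|L(z,a)|^2}{S(a,a)}\,ds.
\]
Then $\sigma$ is a probability measure on $\Gamma$, and $|\phi|=1$ there. By (b), $\bar\phi\,d\sigma=L(z,a)^2dz/(iS(a,a))$. The residue theorem gives, for $h\in A_k$,
\begin{equation}\label{eq:moments}
 \int h\,d\sigma=h(a),\qquad \int h\bar\phi\,d\sigma=\frac{h'(a)}\gamma,\qquad
 \int hq\bar\phi\,d\sigma=\frac{h''(a)}{2\gamma}.
\end{equation}
Let $\cM=\{\bar\phi h:h\in A_k,\ h(a)=0\}$. This space of functions on $\Gamma$ contains $A_k$.

\begin{lemma}\label{lem:w}
For large $k$ there are uniformly bounded functions $w_j\in\cM$ and $C_{ij}=C_{ji}\in\cM$, for $i,j=1,2$, such that:
\begin{enumerate}[(i)]
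\item $1,w_1,w_2$ are real and orthonormal in $L^2(\sigma)$;
\item $w_j$ is a linear combination of $1,\phi,\bar\phi,q,\bar q$ with uniformly bounded coefficients;
\item $w_iw_j=C_{ij}+\overline{C_{ij}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=\int q\,d\sigma$ and $v=q-\gamma\bar\phi-c$. Then $v$ has mean zero and is uniformly bounded by Lemma \ref{lem:harnack}. The function $\phi q$ is in $A_k$ and has value $\gamma$ at $a$. Differentiating (b) shows that $\phi\bar q=\partial_{\bar a}S(\cdot,a)/L(\cdot,a)$ on $\Gamma$. The right side is in $A_k$ and vanishes at $a$. Hence both $v$ and $\bar v$ are in $\cM$.

Write $\omega_j\,dz=\eta_j\,d\sigma$. By \eqref{eq:omegabound} and \eqref{eq:omega}, $\eta_j$ is real and uniformly bounded. This measure annihilates $1$ and $\phi$, and so also $\bar\phi$. Since the only pole of $q$ is at $a$, with residue $1$,
\[
 \int\re(\lambda v)\,\eta_j\,d\sigma=\re\bigl(2\pi i\lambda\,\omega_j(a)\bigr),\qquad\lambda\in\CC.
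\]
By Lemma \ref{lem:indep}, the norm of $\re(\lambda v)$ in $L^2(\sigma)$ is uniformly bounded below for $|\lambda|=1$ and large $k$. Orthonormalizing $\re v$ and $\im v$ gives $w_1,w_2$ satisfying (i) and (ii).

Let $w$ be $v$ or $\bar v$, and let $h=\phi w$. Then
\[
 wv=\bigl(\bar\phi\,(hq-h'(a))-cw\bigr)+\bigl(h'(a)\bar\phi-\gamma w\bar\phi\bigr).
\]
The first term is in $\cM$, and the conjugate of the second is in $A_k$. Both terms are uniformly bounded. Taking conjugates and linear combinations, we get $w_iw_j=f_1+\bar f_2$ with $f_1,f_2\in\cM$ uniformly bounded. Since $w_iw_j$ is real, $C_{ij}=(f_1+f_2)/2$ satisfies (iii).
\end{proof}

Let $B_1=\sum jP_j$ and $B_2=\sum jQ_j$. For small $\eps>0$, define
\[
 W=w_1B_1+w_2B_2,\qquad C=\sum_{i,j}C_{ij}B_iB_j,\qquad \Xi=I+i\eps W-\eps^2C.
\]
Then $W=W^*$ and $C+C^*=W^2$, so $\Xi^*\Xi=I+O(\eps^3)$. Here and below, the implied constants do not depend on $k$, on $\eps$, or on the data in \eqref{eq:real}. The entries of $\Xi$ lie in $\cM$. So, for a suitable fixed $\kappa$,
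\begin{equation}\label{eq:Phieps}
 \Phi_{\eps,k}=(1+\kappa\eps^3)^{-1}\phi\,\Xi\in\mathcal B_m.
\end{equation}

\subsection{The proof of Theorem \ref{thm:planar}}

It is enough to show that $\cR_{m,n}$ is not dense in $\cS_m$. Proposition \ref{prop:sep} then supplies $\pi$, and we take $T=\pi(z)$. Suppose that it is dense.

Fix $\eps$, and let $\Phi_\eps\in\cS_m$ be a cluster point of \eqref{eq:Phieps} as $k\to\infty$. Choose $\Theta\in\cR_{m,n}$ whose first two derivatives at $a$ are within $\eps^3$ of those of $\Phi_\eps$. We may take the function $Z$ in \eqref{eq:real} to be rational. Now choose a large $k$ for which $\Psi=ZU$ is analytic and contractive on $\overline{\Omega_k}$, and the first two derivatives of $\Theta-\phi\Xi$ at $a$ are $O(\eps^3)$. Expanding \eqref{eq:real} shows that, up to terms vanishing to third order at $a$,
\begin{equation}\label{eq:expand}
 \Theta=V^*\Psi V+V^*\Psi(I-VV^*)\Psi V.
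\end{equation}

On $\Gamma$, put $Y=\bar\phi\Psi$ and $N=V^*YV$. Let $\|\cdot\|_2$ be the $L^2(\sigma)$ norm built from the Hilbert--Schmidt norm, and let $\beta=\|W\|_2^2=\tr(B_1^2+B_2^2)$. By \eqref{eq:moments} and \eqref{eq:expand}, $\int(N-\Xi)\,d\sigma=O(\eps^3)$. Since $Y$ is contractive and $\re\Xi=I-\frac12\eps^2W^2$,
\begin{equation}\label{eq:first}
 \max\bigl\{\|YV-V\|_2^2,\ \|Y^*V-V\|_2^2\bigr\}
 \le2\int\tr(I-\re N)\,d\sigma=\beta\eps^2+O(\eps^3).
\end{equation}
As $\Psi'(a)=\gamma\int Y\,d\sigma$, it follows that $(I-VV^*)\Psi'(a)V$ and $V^*\Psi'(a)(I-VV^*)$ are $O(\eps)$. The last term of \eqref{eq:expand} therefore has second derivative $O(\eps^2)$ at $a$. So \eqref{eq:moments} gives
\begin{equation}\label{eq:test}
 \int(N-\Xi)\,w\,d\sigma=O(\eps^2)
\end{equation}
for $w=1,\phi,q$.

Since $I-\re N\succeq0$, \eqref{eq:first} shows that $\re(N-\Xi)$ has norm $O(\eps^2)$ in $L^1(\sigma)$. Taking adjoints in \eqref{eq:test}, we find that it also holds for $w=\bar\phi,\bar q$. By Lemma \ref{lem:w}(ii) it holds for $w_1$ and $w_2$. That is,
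\[
 \int Nw_j\,d\sigma=i\eps B_j+O(\eps^2).
\]
Together with \eqref{eq:first}, this gives
\begin{align*}
 \|YV-V-i\eps VW\|_2^2
 &=\|YV-V\|_2^2-2\eps\re\int\tr\bigl((iW)^*(N-I)\bigr)\,d\sigma+\beta\eps^2\\
 &\le\beta\eps^2-2\beta\eps^2+\beta\eps^2+O(\eps^3)=O(\eps^3).
\end{align*}
In the same way, $\|Y^*V-V+i\eps VW\|_2^2=O(\eps^3)$.

Let $Y_0=\int Y\,d\sigma$ and $Y_j=\eps^{-1}\int Yw_j\,d\sigma$ for $j=1,2$. Integrating the last two estimates against $1$ and $w_j$ gives
\begin{align*}
 Y_0V&=V+O(\eps^{3/2}), & Y_jV&=iVB_j+O(\eps^{1/2}),\\
 Y_0^*V&=V+O(\eps^{3/2}), & Y_j^*V&=-iVB_j+O(\eps^{1/2}).
\end{align*}
Also $\|Y_0\|\le1$ and $\|Y_j\|\le\eps^{-1}$. Hence the selfadjoint matrices $T_j=(Y_jY_0^*-Y_0Y_j^*)/(2i)$ satisfy $T_jV=VB_j+O(\eps^{1/2})$. They are block diagonal with $n\times n$ blocks, because $U$ cancels in $Y_jY_0^*$. Their resolvents at $i$ are block diagonal contractions, and
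\[
 (T_j-i)^{-1}V-V(B_j-i)^{-1}=(T_j-i)^{-1}(VB_j-T_jV)(B_j-i)^{-1}=O(\eps^{1/2}).
\]

Finally, let $\eps\to0$ along a sequence, and form the algebra $\fT$ of Lemma \ref{lem:pi} from the corresponding isometries $V$. It contains $(B_1-i)^{-1}$ and $(B_2-i)^{-1}$, and hence all the $P_j$ and $Q_j$. So $\fT=M_m(\CC)$, a contradiction.\qed

\begin{remark}
Unlike Theorem \ref{thm:main}, Theorem \ref{thm:planar} is not a complete classification. It says nothing about compact sets whose interior components are all simply or doubly connected, and in particular nothing about sets with empty interior.
\end{remark}

\end{document}
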